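\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}

\begin{document}

\title[The Gauss-Bonnet inequality in all dimensions]{The Gauss-Bonnet inequality and the homotopical $2$-systole conjecture in all dimensions}
\author{Claude}
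\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^n$ be a closed manifold with nonnegative scalar curvature. Suppose that some cohomology class of degree $n-2$ of its fundamental group, with possibly twisted rational coefficients, is nonzero on $M$. We prove that $M$ is flat or has Gauss-Bonnet quantity at most $8\pi$, with equality exactly when the universal covering is the Riemannian product of a $2$-sphere and $\R^{n-2}$. The hypothesis holds if $M$ dominates a manifold whose universal covering has no rational homology above degree two. This removes the restriction $n\leq5$ from the theorems of J.~Zhu and proves his homotopical $2$-systole conjecture in every dimension.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Gauss-Bonnet inequality in all dimensions}
Every metric on the $2$-sphere has total scalar curvature $8\pi$. Schoen and Yau \cite{SY} found that an inequality of this kind survives in dimension three: a closed two-sided stable minimal surface $\Sigma$ in $(M^3,g)$ satisfies $\int_\Sigma R(g)\,\mathrm d\mu\leq4\pi\chi(\Sigma)$. Bray, Brendle and Neves \cite{BBN} deduced the sharp estimate
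\begin{equation}\label{Eq: systole}
\min_MR(g)\cdot\sys_2(M,g)\leq8\pi
\end{equation}
for closed $3$-manifolds with $\pi_2\neq0$. Here the \emph{homotopical $2$-systole} $\sys_2$ is the infimum of the areas of homotopically non-trivial smooth maps $\mathbf S^2\to M$.

To study higher dimensions, Zhu \cite{Zhu} introduced the \emph{Gauss-Bonnet quantity}
$$
Q_{GB}(M,g)=\inf\left\{\left.\int_{\mathbf S^2}R(g)\circ\iota\,\mathrm d\mu_{\iota^*g}\,\right|\,\iota:\mathbf S^2\to M\text{ smooth},\ [\iota]\neq0\right\}.
$$
He considered closed orientable manifolds $M^n$ with a map of nonzero degree to a closed orientable manifold whose universal covering has $H_k(\,\cdot\,;\mathbf Z)=0$ for all $k\geq3$. For $n\leq5$ he proved that a metric with $R(g)\geq0$ on such a manifold is flat or has $Q_{GB}\leq8\pi$, and he determined the case of equality. This settled the following conjecture up to dimension five.

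\begin{conjecture}[Zhu \cite{Zhu}]\label{Conj}
A closed Riemannian manifold with $R(g)\geq2$ and with universal covering homotopy equivalent to $\mathbf S^2$ satisfies $\sys_2\leq4\pi$.
\end{conjecture}

The restriction $n\leq5$ comes from the proof of the aspherical conjecture by Chodosh and Li \cite{CL} and Gromov \cite{Gro}. In higher dimensions, sharp estimates for general metrics have been obtained when $n-2$ directions for slicing are given in advance. See \cite{Zhu20} for manifolds dominating $\mathbf S^2\times T^{n-2}$ with $n\leq7$, \cite{GZ} for related Gauss-Bonnet inequalities, and Wang and Xie \cite{WX} for manifolds mapped to a convex polyhedron, in every dimension. Dirac operators give bounds for the stable $2$-systole \cite{Str,CHZ}, which is a different invariant. Recent preprints of OpenAI prove in all dimensions that positive scalar curvature forces rational inessentiality \cite{O1} and that a positive lower bound controls the Urysohn $(n-2)$-width \cite{O2,O3}. These statements contain the aspherical conjecture, but they give no area estimate. As far as we know, Conjecture \ref{Conj} has remained open for every $n\geq6$.

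We remove the restriction on the dimension, and we need only the following topological condition.

\begin{definition}
Let $M$ be a closed connected manifold and $\Gamma=\pi_1(M)$. We call $M$ \emph{rationally essential in degree $k$} if the map $H^k(\Gamma;A)\to H^k(M;A)$ induced by the classifying map is nonzero for some $\Q\Gamma$-module $A$.
\end{definition}

The module may have infinite dimension over $\Q$. The simplest case is that $H_k(M;\Q)\to H_k(\Gamma;\Q)$ is nonzero.

\begin{theorem}\label{Thm: main}
Let $n\geq2$, and let $(M^n,g)$ be a closed connected Riemannian manifold with $R(g)\geq0$ which is rationally essential in degree $n-2$. Then exactly one of the following holds:
\begin{itemize}
\item $(M,g)$ is flat;
\item the universal covering is isometric to $(\mathbf S^2,g_1)\times\R^{n-2}$, where $g_1$ has nonnegative curvature, and $Q_{GB}(M,g)=8\pi$;
\item some smooth map $\iota:\mathbf S^2\to M$ of infinite order in $\pi_2(M)$ satisfies $\int R(g)\circ\iota\,\mathrm d\mu_{\iota^*g}<8\pi$, so that $Q_{GB}(M,g)<8\pi$.
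\end{itemize}
\end{theorem}

For $n\geq3$, the example $\mathbf S^3\times T^{n-3}$ shows that the degree $n-2$ cannot be lowered, and $\mathbf{RP}^n$ shows that torsion coefficients cannot be allowed in general. The next statement shows that \cite[Theorems 1.2 and 1.3]{Zhu} hold for all $n$, even with rational homology and with a target that is not a manifold.

\begin{theorem}\label{Thm: dominated}
Let $M^n$, $n\geq2$, be closed, connected and oriented. Let $\varphi:M\to X$ be a map to a connected CW complex with $\varphi_*[M]\neq0$ in $H_n(X;\Q)$. Assume that the universal covering $\hat X$ has $H_k(\hat X;\Q)=0$ for all $k\geq3$. Then $M$ is rationally essential in degree $n-2$. Hence Theorem \ref{Thm: main} applies to every metric of nonnegative scalar curvature on $M$.
\end{theorem}

\begin{corollary}\label{Cor: systole}
Let $(M^n,g)$ be as in Theorem \ref{Thm: main}, with $R(g)>0$. Then $\pi_2(M)\neq0$ and \eqref{Eq: systole} holds. Equality holds if and only if the universal covering is homothetic to $\mathbf S^2(1)\times\R^{n-2}$. In particular, Conjecture \ref{Conj} is true in every dimension.
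\end{corollary}

These results follow from an estimate that also says which classes contain small spheres. For a smooth function $f$ let
$$
R(g,f)=R(g)+2\Delta f-|\mathrm df|^2
$$
be Perelman's weighted scalar curvature. We write $A^*=\operatorname{Hom}_\Q(A,\Q)$, and we use the same letter for a class or function and its pull-backs under classifying maps and projections.

\begin{theorem}\label{Thm: weighted}
Let $(M^n,g)$, $n\geq2$, be closed, connected and oriented, and let $f,\sigma$ be smooth functions with $R(g,f)>\sigma>0$. Suppose that $\alpha\in H^{n-2}(\Gamma;A)$ and $\beta\in H^2(M;A^*)$ satisfy $\langle\alpha\cup\beta,[M]\rangle\neq0$. Then there is a smooth map $\iota:\mathbf S^2\to M$ with
$$
\iota^*\beta\neq0\quad\text{and}\quad\int_{\mathbf S^2}\sigma\circ\iota\,\mathrm d\mu_{\iota^*g}\leq8\pi.
$$
\end{theorem}

Let us describe the proof and its sources. The framework is that of \cite{O1}. There a parameter manifold turns a class in $H^n(\Gamma;\Q)$ into the degree of a map to some $\R^q$. The metric is then enlarged until this map is as contracting as one likes, at a cost in scalar curvature that is only logarithmic in $q$. In our setting one would like a map whose fibers are surfaces. The obstacle is that Zhu's hypothesis only provides a class with twisted coefficients, and the monodromy prevents a direct representation of such a class by a manifold. Our main new point is that \emph{one extra dimension removes this obstacle} (Lemma \ref{Lem: untwisting}). We obtain a map with three-dimensional fibers on which $\beta$ is nonzero. We replace a fiber by a smooth $3$-manifold with almost the original pointwise curvature bound, and find the sphere there by a theorem of Meeks and Yau.

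To reach dimension three we must pass the singularities of $\mu$-bubbles. We use a superharmonic function with poles on the singular set, as in the conformal blow-up method \cite{BW,BZ}, and we let the prescribed mean curvature blow up there, an idea from \cite{O2,Bi}. The rigidity argument is Zhu's. What we take from the recent preprints is proved here in the form we need, so the proof does not depend on their results.

Section 2 contains the analytic preparations. Section 3 contains the untwisting argument and the proofs of the theorems.

\section{Preparations}
\subsection{Weighted scalar curvature}
Put $\Div_fV=\Div V-V(f)$, $\Delta_f=\Div_f\nabla$ and $\Ric_f=\Ric+\nabla^2f$. For positive functions $v_1,v_2$, direct computation gives
\begin{equation}\label{Eq: weight}
R(g,f-\log v_1v_2)=R(g,f)-\frac{2\Delta_fv_1}{v_1}-\frac{2\Delta_fv_2}{v_2}+\Big|\mathrm d\log\frac{v_1}{v_2}\Big|^2.
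\end{equation}
Let $\Sigma$ be a hypersurface with unit normal $\nu$, second fundamental form $\II=\nabla\nu$ and weighted mean curvature $H_f=\tr\II-\nu(f)$. Write $R(\Sigma,f)$ for the weighted scalar curvature of the induced metric and weight. The Gauss equation and the variation of $H_f$ with normal speed $v$ are
\begin{align}
R(g,f)&=R(\Sigma,f)+2\Ric_f(\nu,\nu)+|\II|^2-H_f^2,\label{Eq: Gauss}\\
\dot H_f&=-\Delta^\Sigma_fv-\big(|\II|^2+\Ric_f(\nu,\nu)\big)v.\label{Eq: variation}
\end{align}
Suppose that $\Sigma=\partial\Omega$ is a stable critical point of $\int_{\partial\Omega}e^{-f}+\int_\Omega he^{-f}$. Then $H_f=-h$, and these two formulas give
\begin{equation}\label{Eq: stability}
\int_\Sigma\Big(2|\mathrm d\psi|^2+\big(R(\Sigma,f)-R(g,f)-h^2+2\nu(h)\big)\psi^2\Big)e^{-f}\,\mathrm d\mu\geq0
\end{equation}
for all $\psi$ compactly supported in the regular part. With $h=0$ the same holds for two-sided immersions that are stable for the weighted area.

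\subsection{Stretching the metric}
This subsection gives a weighted form of the shortening procedure of \cite{O1}. Fix $m\geq3$. Since $\int_1^24s^{-3}\,\mathrm ds>1$, there is a smooth function $\chi$ with
$$
\chi=m^{-2}\text{ on }[0,1],\qquad\chi=1\text{ on }[2,\infty),\qquad0\leq\chi'(s)\leq4s^{-3}.
$$
Given $(g,f)$ and a smooth function $u$, put $s=|\mathrm du|_g$, $W=\sqrt{1+\chi(s)s^2}$ and
\begin{equation}\label{Eq: deformation}
g'=g+\chi(s)\,\mathrm du^2,\quad f'=f+\log W,\quad V=\frac{\sqrt{\chi(s)}}{W}\nabla u,\quad k=|V|_g.
\end{equation}
Then $g'$, $f'$, $V$ and $k^2=1-W^{-2}$ are smooth, the weighted volume measure is unchanged, and
\begin{equation}\label{Eq: inverse}
(g')^{-1}=g^{-1}-V\otimes V,\qquad|\mathrm du|_{g'}=s/W\leq2.
\end{equation}
The next computation is taken from \cite[Section 3]{O3}.

\begin{lemma}\label{Lem: rank one}
Let $h=\Div_fV$. On $\{\mathrm du\neq0\}$, with $\nu=\nabla u/s$, we have
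$$
R(g',f')\geq R(g,f)+h^2+2V(h)+\nu(k)^2.
$$
\end{lemma}
\begin{proof}
The level sets $\Sigma$ of $u$ move with speed $v=1/s$ and have $H_f=\Div_f\nu$. For a function $c$ put $\mathcal N(c)=(\Div_f(c\nu))^2+2c\,\nu(\Div_f(c\nu))$. By \eqref{Eq: weight}--\eqref{Eq: variation},
$$
R(g,f)=R(\Sigma,f-\log v)-|\mathrm d^\Sigma\log v|^2-|\II|^2-\mathcal N(1).
$$
Passing to $(g',f')$ preserves the metric on $\Sigma$ and the operator $\Div_f$. It replaces $v,\nu,\II$ by $Wv,\nu/W,\II/W$. So the first term is unchanged and $|\II|$ does not increase. The form $\mathrm d^\Sigma\log v$ is multiplied by $1-sW'(s)/W$, which lies in $[-1,1]$ by the choice of $\chi$. Finally $\mathcal N(1)$ is replaced by $\mathcal N(1/W)$. The expression
$$
\mathcal N(c)+\nu(c)^2=c^2\big(H_f^2+2\nu(H_f)\big)+2H_f\,\nu(c^2)+\nu(\nu(c^2))
$$
is linear in $c^2$, and $k^2+W^{-2}=1$. Hence $\mathcal N(1)-\mathcal N(1/W)\geq\mathcal N(k)+\nu(k)^2$. Since $\mathcal N(k)=h^2+2V(h)$, the lemma follows.
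\end{proof}

Let $(\hat M^n,\hat g)$ be the universal covering of a closed Riemannian manifold, with deck group $\Gamma$. We call a smooth tensor on $\hat M$ \emph{bounded} if it and each of its covariant derivatives are bounded. Let $\hat P\to P$ be a principal $\Gamma$-covering of a manifold. A \emph{family} over $P$ is a $\Gamma$-equivariant map from $\hat P$ to bounded tensors which is smooth for each of the uniform $C^j$ norms. In this subsection all differentials and curvatures are taken on $\hat M$, with the parameter fixed.

\begin{lemma}[Stretching lemma]\label{Lem: stretching}
Let $g\geq g_0\geq\hat g$ be bounded metrics and let $\lambda,\delta>0$. Let $f,\rho$ be bounded functions with $|\mathrm d\rho|_{g_0}\leq\lambda$. There is a bounded function $\phi$ with $|\phi-\rho|<\pi\delta/2$ such that the deformation \eqref{Eq: deformation} with $u=8\phi/\lambda$ satisfies $|\mathrm d\phi|_{g'}\leq\lambda/4$ and
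\begin{equation}\label{Eq: loss}
R(g',f')\geq R(g,f)-\frac{100\lambda^2\log m}{\delta^2}\big(|V|_{g_0}^2+m^{-2}\big).
\end{equation}
If the data are families over $P$, then so is $\phi$.
\end{lemma}
\begin{proof}
Put $a=1-1/\log m\in(0,1)$ and $L=2\lambda\delta^{-1}\log m$. Among bounded functions with $\sup|\phi-\rho|<\pi\delta/2$ we solve
\begin{equation}\label{Eq: PDE}
h:=\Div_fV=L\omega t,\qquad\omega=(k^2+m^{-2})^{a/2},\quad t=\tan\frac{\phi-\rho}{\delta}.
\end{equation}
Note that $\omega\geq\max\{k,1/m\}$. A solution satisfies
\begin{equation}\label{Eq: Vh}
V(h)=Lt\,V(\omega)-\frac{L\omega}{\delta}(1+t^2)E,\qquad E:=V(\rho)-V(\phi)\leq\lambda\Big(|V|_{g_0}-\frac{ks}{8}\Big).
\end{equation}

{\it Step 1. Existence.} The derivative of $V$ with respect to $\nabla u$ has the positive eigenvalues $k/s$ and $k'(s)$, both equal to $1/m$ at $s=0$. So the linearization of \eqref{Eq: PDE} at a function in our class is uniformly elliptic with bounded coefficients, and its zeroth order coefficient is at most $-L/(m\delta)$. By exhaustion, the maximum principle and Schauder estimates, it is an isomorphism $C^{j+2,1/2}\to C^{j,1/2}$ of uniform H\"older spaces. The difference of two solutions satisfies a linear equation of the same type, so solutions are unique. Uniqueness and the implicit function theorem give the assertion on families.

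Replace $\rho$ by $\tau\rho$ with $0\leq\tau\leq1$. At $\tau=0$ the solution is $\phi=0$, and solvability is an open condition in $\tau$. It remains to find estimates independent of $\tau$. We use Omori's maximum principle \cite{Om}: a bounded function approaches its supremum along points where its gradient is $o(1)$ and its Hessian is at most $o(1)$. Applied to $\pm(\phi-\tau\rho)$, it bounds $\pm h$ from above at such points in terms of the data. Since $\omega\geq1/m$, we get $|t|\leq C$ everywhere.

For the gradient let $\Theta=1/W$, and suppose that $\inf\Theta<1/20$. Where $\Theta<1/20$ we have $s>2$, $\Theta s=k$ and $k^2>4/5$. There $h$ is the weighted mean curvature of the graph of $u$ in $\hat M\times\R$ for the normal $\mathbf n=(V,-\Theta)$. Applying \eqref{Eq: variation} to vertical translations gives, on the graph,
$$
\Delta_f\Theta+\big(|\II|^2+\Ric_f(\mathbf n,\mathbf n)\big)\Theta=-\Theta V(h).
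$$
Along an Omori sequence for $\inf\Theta$ we therefore have $\Theta V(h)\leq C\Theta+o(1)$. Along the same sequence $V(\omega)\to0$, and $\Theta E\leq\lambda(\Theta-k^2/8)\leq-\lambda/20$. So \eqref{Eq: Vh} gives $\Theta V(h)\geq L\lambda/(20m\delta)-o(1)$. This bounds $\inf\Theta$ from below, and hence $s$ from above. The interior estimates of \cite[Theorem 13.1 and Chapter 6]{GT} now bound all derivatives. Thus solvability is also a closed condition, and \eqref{Eq: PDE} has a solution.

{\it Step 2. The estimates.} The bound for $\mathrm d\phi$ follows from \eqref{Eq: inverse}. Nothing changes on the interior of $\{\mathrm du=0\}$, so by continuity it suffices to prove \eqref{Eq: loss} where $\mathrm du\neq0$. Since $0\leq k\,\partial_k\omega\leq a\omega$,
$$
2|Lt\,V(\omega)|\leq2a|h||\nu(k)|\leq a^2h^2+\nu(k)^2.
$$
Put $b=|V|_{g_0}\leq k$. Lemma \ref{Lem: rank one} and \eqref{Eq: Vh} give
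$$
R(g',f')-R(g,f)\geq(1-a^2)L^2\omega^2t^2-\frac{2L\omega}{\delta}(1+t^2)E\geq-\frac{2L}{\delta}\omega E,
$$
because $E\leq\lambda b\leq\lambda\omega$ and $(1-a^2)L\geq2\lambda/\delta$. We may assume $E>0$. If $s\geq1$, this forces $k\leq8b$. If $s\leq1$, then $k\leq1/m$. Also $\omega\leq e\,(k+1/m)$, since $m^{1-a}=e$. Therefore
$$
\omega E\leq e\lambda(8b+2/m)b\leq25\lambda(b^2+m^{-2}),
$$
which proves \eqref{Eq: loss}.
\end{proof}

\begin{proposition}\label{Prop: shortening}
Let $f$ be a $\Gamma$-invariant smooth function on $\hat M$, and let $G_1,\dots,G_q$ be families of functions over $P$ with $|\mathrm dG_j|_{\hat g}\leq\lambda$. For every $\lambda'>0$ there are families $g'\geq\hat g$, $f'$ and $G'_j$ with $|G'_j-G_j|\leq1/2$, $|\mathrm dG_j'|_{g'}\leq\lambda'$ and
$$
R(g',f')\geq R(\hat g,f)-10^4(n+1)\lambda^2\log(q+2).
$$
\end{proposition}
\begin{proof}
Take $m=q+2$. Apply Lemma \ref{Lem: stretching} to the $q$ functions in turn, each time with the current metric and weight, and always with $g_0$ equal to the metric at the start of this round. By \eqref{Eq: inverse} the vector fields produced satisfy $\sum_jV_j\otimes V_j\leq g_0^{-1}$, so $\sum_j|V_j|_{g_0}^2\leq n$. The round therefore costs at most $100(n+1)\lambda^2\delta^{-2}\log m$. The metrics increase, so at its end all $q$ new functions have gradient at most $\lambda/4$.

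Perform rounds $i=0,1,\dots$ with $\lambda_i=4^{-i}\lambda$ and $\delta_i=2^{-i}/7$ until the gradients are at most $\lambda'$. The total displacement is at most $\pi/7<1/2$, and $\sum\lambda_i^2\delta_i^{-2}\leq100\lambda^2$.
\end{proof}

\subsection{Cutting in all dimensions}
Let $U$ be an oriented $(p+3)$-manifold without boundary, and let $\theta:U\to\R^p$ be continuous with compact zero set. Denote by $[\theta]\in H_3(U;\mathbf Z)$ the Poincar\'e dual of the pull-back of the generator of $H^p(\R^p,\R^p\setminus0)$. It is the class of $\theta^{-1}(0)$ if $0$ is a regular value. It is invariant under homotopies whose zeros stay in a compact set.

\begin{definition}
Let $g$ be a metric on $U$, not necessarily complete, and let $f,\sigma$ be smooth functions. A map $h:U\to[-\infty,\infty]^p$ is \emph{$\sigma$-admissible} if:
\begin{itemize}
\item each $\theta_i=\arctan h_i$ is locally Lipschitz, and the set $U_h$ where all $h_i$ are finite is relatively compact in $U$;
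\item there are a constant $\kappa>2$ and a continuous field $B\geq0$ of quadratic forms such that $R(g,f)>\sigma+\tr_gB$ and, almost everywhere on $\{|h_i|<\infty\}$,
\begin{equation}\label{Eq: admissible}
\kappa|\mathrm dh_i(v)|\leq h_i^2+B(v)\quad\text{for all unit vectors }v.
\end{equation}
\end{itemize}
We put $[h]=[\theta]$.
\end{definition}

A cut with normal $\nu$ will cost $B(\nu)$. The successive normals are orthogonal, so $\tr B$ pays for all the cuts together.

\begin{proposition}[Cutting]\label{Prop: cutting}
If $h$ is $\sigma$-admissible, there are a closed oriented smooth $3$-dimensional submanifold $Y\subset U$ with $[Y]=[h]$ and a smooth function $f_Y$ on $Y$ with $R(Y,f_Y)>\sigma$.
\end{proposition}
\begin{proof}
If $p=0$, then $U$ is compact and we take $Y=U$. Let $p\geq1$ and $d=p+3$. By induction it suffices to find a hypersurface $U'\subset U$, a weight $f'$ on it, and a $\sigma$-admissible map $h'$ on $U'$ whose class is $\pm[h]$ in $U$.

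{\it Step 1. Smoothing.} Shrink $U$ to the interior of a compact smooth domain, still containing $\overline{U_h}$, and add a small multiple of $g$ to $B$. We may then assume $\kappa\leq5/2$ and $R(g,f)\geq\sigma+\tr B+\epsilon$ for some $\epsilon>0$. Condition \eqref{Eq: admissible} says that almost everywhere
$$
\kappa|\mathrm d\theta_i(v)|\leq\sin^2\theta_i+B(v)\cos^2\theta_i.
$$
This is a convex condition on $\mathrm d\theta_i$, and the right side is continuous with a positive lower bound. So it persists, with a slightly smaller $\kappa>2$, if we multiply $\theta$ by a constant slightly larger than $1$, mollify it at a small scale, and add a small constant vector. We do this so that the new $|\theta_i|$ exceeds $\pi/2$ wherever the old one equals $\pi/2$. Redefine $h_i$ as $\tan\theta_i$ where $|\theta_i|<\pi/2$, and as $\pm\infty$ where $\pm\theta_i\geq\pi/2$. The new map is admissible and has the same class.

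Regard $U$ as an open subset of a closed oriented manifold $\tilde U$, namely its double, and extend $g,f,\theta$ smoothly. No inequality is required outside $U$. By choosing the constant vector we make $\pm\pi/2$ regular values of $\theta_1$ on $\tilde U$.

{\it Step 2. The $\mu$-bubble.} Let $\Omega_0=\{\theta_1<0\}$. Minimize
$$
\int_{\partial^*\Omega}e^{-f}+\int_{\tilde U}(\mathbf 1_\Omega-\mathbf 1_{\Omega_0})h_1e^{-f}
$$
among Caccioppoli sets with $\Omega\triangle\Omega_0\Subset\{|\theta_1|<\pi/2\}$. A minimizer exists by the usual barrier argument \cite[Proposition 2.1]{Zhu21}, which works in any dimension. Indeed, the level sets of $\theta_1$ near $\pm\pi/2$ have bounded $H_f$ while $h_1\to\pm\infty$, so truncating along two fixed such level sets does not increase the functional. The boundary $\Sigma$ of the minimizer is a compact subset of $\{|\theta_1|<\pi/2\}$. It is smooth, with bounded mean curvature, outside a compact set $S$ of Hausdorff dimension at most $d-8$, and $S$ is empty if $d\leq7$ (see \cite[Part III]{Mag} and \cite{Mor}).

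Let $\theta'=(\theta_2,\dots,\theta_p)$. Since $p-1=d-4$, the set $\theta'(S)$ has measure zero. After a further small translation, $0\notin\theta'(S)$, and $0$ is a regular value of $\theta'$ on both $U$ and $\Sigma\setminus S$. In the $4$-manifold $U\cap\{\theta'=0\}$, the sets $\Omega$ and $\Omega_0$ differ only inside $U_h$. Hence the closed $3$-manifold $\Sigma\cap U\cap\{\theta'=0\}$ represents $\pm[h]$.

{\it Step 3. A barrier around $S$.} If $S$ is empty, put $w=1$, $B'=B|_\Sigma$ and $h'=(h_2,\dots,h_p)$, and go to Step 4. Otherwise $d\geq8$. Choose $r_0>0$ with $\max_{i\geq2}|\theta_i|>r_0$ on $S$. Define $J(s)=\sqrt\Lambda\tan(\pi|s|/2r_0)$ for $|s|<r_0$, and $J(s)=\infty$ otherwise. Then $|J'|=\pi(J^2+\Lambda)/(2r_0\sqrt\Lambda)$. We fix $\Lambda\geq15$ so large that, where $J(\theta_i)$ is finite and differentiable,
\begin{equation}\label{Eq: J}
\kappa|\mathrm dJ(\theta_i)|\leq J(\theta_i)^2+\Lambda.
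\end{equation}

Let $l=d-4$. Let $r$ be the distance in $\tilde U$ from a point, smoothly capped at a fixed scale below the injectivity radius. On $\Sigma\setminus S$ the mean curvature is bounded, so $\Delta_f^\Sigma r^2=2(d-1)+O(r)$. Hence
$$
\Delta_f^\Sigma r^{-l}=l\,r^{-l-2}\big((l+2)|\mathrm d^\Sigma r|^2-(d-1)+O(r)\big)\leq-r^{-l-2}+C_0,
$$
with $C_0$ independent of the point. Given $\delta>0$, cover $S$ by finitely many open balls with centers $x_j$ and radii $\rho_j$ such that $\sum\rho_j^{d-7}\leq\delta$. Let $r_j$ be the capped distance from $x_j$, and define on $\Sigma\setminus S$
$$
w=1+\sum_j\rho_j^{d-7}r_j^{-l}.
$$
H\"older's inequality gives $-\Delta_f^\Sigma w\geq\delta^{-2/l}(w-1)^{1+2/l}-C_0\delta$. Also $w\geq2^{-l}\rho_j^{-3}$ on $\{r_j\leq2\rho_j\}$. So for small $\delta$ we have
\begin{equation}\label{Eq: w}
-\frac{\Delta_f^\Sigma w}{w}>(d-1)\Lambda\mathbf 1_{\{w\geq2\}}-\epsilon,\qquad\sqrt w-2>\frac3{\rho_j}\ \text{ on }\{r_j\leq2\rho_j\}.
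\end{equation}
Let $c(w)\in[0,1]$ be continuous, equal to $0$ for $w\leq2$ and to $1$ for $w\geq4$. On $(\Sigma\setminus S)\cap U$ define
\begin{align*}
B'&=B|_\Sigma+\tfrac12(\mathrm d\log w)^2+\Lambda c(w)\,g|_\Sigma,\\
\Psi&=\max\Big\{(\sqrt w-2)_+,\ \max_{j:\,r_j\leq2\rho_j}\frac{3}{(r_j-\rho_j)_+}\Big\}\in[0,\infty].
\end{align*}
By the second part of \eqref{Eq: w}, $\arctan\Psi$ is locally Lipschitz, and $w>4$ wherever $\Psi>0$. Moreover $\Psi=\infty$ near $S$.

We claim that $\Psi$ satisfies \eqref{Eq: admissible} with $B'$ in place of $B$. For the functions $3/(r_j-\rho_j)$ this holds because $\kappa\leq3$. For $\sqrt w-2$ on $\{w>4\}$ it follows from
$$
\kappa|\mathrm d\sqrt w(v)|\leq\tfrac{25}{32}w+\tfrac12(\mathrm d\log w(v))^2,\qquad\tfrac{25}{32}w\leq(\sqrt w-2)^2+15.
$$
The condition is preserved by maxima and minima, so the claim holds. For $i\geq2$ put
$$
h_i'=\sgn(\theta_i)\max\big\{|h_i|,\min\{\Psi,J(\theta_i)\}\big\}.
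$$
Then $\arctan h_i'$ is locally Lipschitz. Where $\Psi=0$ we have $h_i'=h_i$, and where $\Psi>0$ we have $B'\geq\Lambda g$. By the claim and \eqref{Eq: J}, each $h_i'$ satisfies \eqref{Eq: admissible} with $B'$. At every point near $S$ some $h'_i$ is infinite, by the choice of $r_0$.

{\it Step 4. The new weight.} The set where all $h_i'$ are finite lies in $\Sigma\cap U_h$ and stays away from $S$. Choose a smooth open set $U'\Subset(\Sigma\setminus S)\cap U$ containing its closure. Since $h_i'$ has the sign of $\theta_i$, Step 2 shows that $[h']=\pm[h]$ in $U$.

On each component of $U'$ let $\psi>0$ be a first Dirichlet eigenfunction of the form \eqref{Eq: stability} for $h_1$. By \eqref{Eq: admissible},
$$
R(\Sigma,f)-2\Delta_f^\Sigma\psi/\psi\geq R(g,f)-B(\nu)\geq\sigma+\tr_\Sigma B+\epsilon.
$$
Put $f'=f-\log(\psi\sqrt w)$. From \eqref{Eq: weight} and \eqref{Eq: w} we obtain
$$
R(U',f')\geq\sigma+\tr_\Sigma B+\epsilon-\frac{\Delta_f^\Sigma w}{w}+\frac12|\mathrm d\log w|^2>\sigma+\tr B'.
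$$
Thus $h'$ is $\sigma$-admissible on $U'$.
\end{proof}

\subsection{Spheres in dimension three}
\begin{lemma}\label{Lem: three}
Let $(Y^3,g)$ be closed and oriented with $R(g,f)>0$. Let $\beta$ be a nonzero class of degree two on $Y$ with coefficients in a local system of $\Q$-vector spaces. Then there is an immersion $\iota:\mathbf S^2\to Y$ with $\iota^*\beta\neq0$ and $\int R(g,f)\circ\iota\,\mathrm d\mu_{\iota^*g}\leq8\pi$.
\end{lemma}
\begin{proof}
We may assume that $Y$ is connected. Since $(-4\Delta+R(g))e^{-f/2}>0$, the operator $-4\Delta+R(g)$ is positive, and so is the conformal Laplacian $-8\Delta+R(g)$. Hence $Y$ admits positive scalar curvature and has no aspherical prime summand \cite[Theorem 8.1]{GL}. Thus $\pi=\pi_1(Y)$ is a free product of finite and infinite cyclic groups, and $H^2(\pi;A)=0$ for every $\Q\pi$-module $A$. The exact sequence
$$
H^2(\pi;A)\to H^2(Y;A)\to\operatorname{Hom}_\pi(\pi_2(Y),A)
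$$
shows that $\beta$ does not vanish on $\pi_2(Y)$.

By Meeks and Yau \cite[Theorem 7]{MY}, $\pi_2$ of a closed Riemannian $3$-manifold is generated as a $\pi_1$-module by smooth immersed spheres which minimize area in their homotopy classes. Apply this to the metric $e^{-f}g$, whose area is the weighted area of $g$, and let $\iota$ be a generator with $\iota^*\beta\neq0$. Taking $h=0$ and $\psi=e^{f/2}$ in \eqref{Eq: stability} gives
$$
\int_{\mathbf S^2}R(g,f)\circ\iota\,\mathrm d\mu\leq\int_{\mathbf S^2}\Big(R(\iota^*g)-\tfrac12|\mathrm d(f\circ\iota)|^2\Big)\mathrm d\mu\leq8\pi.\qedhere
$$
\end{proof}

\section{Proof of main theorems}
\subsection{Untwisting argument}
A $\Q\Gamma$-module $A$ defines a local system on every space with a principal $\Gamma$-covering, and classes in $H^*(\Gamma;A)$ pull back to such a space. The next lemma represents a twisted homology class by a manifold with one extra dimension.

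\begin{lemma}[Untwisting lemma]\label{Lem: untwisting}
Let $\mathcal W$ be a manifold with a principal $\Gamma$-covering $\hat{\mathcal W}$, let $\mathcal W'\subset\mathcal W$ be open, and let $\zeta\in H_l(\mathcal W,\mathcal W';A)$. There are a compact oriented smooth $(l+1)$-manifold $P$, a map $j:(P,\partial P)\to(\mathcal W,\mathcal W')$ and a class $\eta\in H^1(P;j^*A)$ such that $j_*(\eta\cap[P])=\zeta$.
\end{lemma}
\begin{proof}
Let $BA$ be the bar construction of the discrete abelian group $A$. The group $\Gamma$ acts on it, and $H_i(BA;\Q)=\bigwedge^i_\Q A$. Consider the bundle $\mathcal E=\hat{\mathcal W}\times_\Gamma BA$ over $\mathcal W$ and its restriction $\mathcal E'$ to $\mathcal W'$. The rational homology of $(\mathcal E,\mathcal E')$ is computed by the double complex $C_*(\hat{\mathcal W},\hat{\mathcal W}')\otimes_\Gamma C_*(BA)$, whose spectral sequence has
$$
E^2_{k,i}=H_k\big(\mathcal W,\mathcal W';\textstyle\bigwedge^iA\big).
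$$
Multiplication by $2$ on $A$ induces a map of this spectral sequence which acts on the $i$-th row by $2^i$. So all differentials vanish from the second page on. (This device is known as Lieberman's trick.) Therefore $\zeta\in E^2_{l,1}$ is represented by a cycle $z$ of total degree $l+1$ whose components have first degree at most $l$.

The bar cochain $[a]\mapsto a$ is an equivariant cocycle and defines $\eta_0\in H^1(\mathcal E;A)$. Up to sign, capping with $\eta_0$ and projecting to $\mathcal W$ applies this cochain to the component of $z$ of bidegree $(l,1)$. The result is $\pm\zeta$. By Thom's theorem for pairs \cite{CF}, a nonzero multiple of $[z]$ is the image of the fundamental class of a compact oriented manifold $(P,\partial P)$. Let $j$ be its projection to $\mathcal W$, and let $\eta$ be the appropriate rational multiple of the pull-back of $\eta_0$.
\end{proof}

In what follows $|\cdot|$ is the maximum norm on $\R^q$. The next proposition is modeled on \cite[Section 3]{O1}, which treats untwisted classes of degree $n$. The distance profiles, the ordered complex, its thickening and the averaging over orders all appear there.

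\begin{proposition}\label{Prop: map}
Let $M,g,\alpha,\beta$ be as in Theorem \ref{Thm: weighted}. There is a constant $C_1$ such that for every large $D$ we can find an integer $1\leq q\leq e^{C_1D}$, an oriented $(q+3-n)$-manifold $P$ without boundary, a principal $\Gamma$-covering $\hat P$, a class $\eta\in H^1(P;A)$ and a smooth map
$$
G:Z=(\hat M\times\hat P)/\Gamma\to\R^q
$$
with the following properties:
\begin{itemize}
\item[(i)] the components of $G$ are families over $P$ with gradient at most $5/D$ along $\hat M$;
\item[(ii)] the set $\{|G|\leq1\}$ is compact;
\item[(iii)] $\langle\eta\cup\beta,[G]\rangle\neq0$, where $[G]\in H_3(Z;\mathbf Z)$ is the class of the zero set.
\end{itemize}
\end{proposition}
\begin{proof}
{\it Step 1. Coordinates at scale $D$.} Fix $x_0\in\hat M$. For large $D$ there is a smooth function $\rho:\hat M\to[0,4]$, supported in the $D$-ball about $x_0$, with $|\mathrm d\rho|\leq5/D$ and with $\rho=4$ on the closed ball of radius $\diam M$. Let
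$$
\Gamma_D=\{\gamma:\dist(x_0,\gamma x_0)\leq2D\},\qquad N=\#\Gamma_D,\qquad q=N^2.
$$
Volume comparison gives $q\leq e^{C_1D}$.

Let $K$ be the locally finite simplicial complex whose simplices are the sets $\tau\subset\Gamma$ with $\tau^{-1}\tau\subset\Gamma_D$. Each has at most $N$ vertices. For $x\in\hat M$, the elements $\gamma$ with $\dist(x,\gamma x_0)\leq D$ span a closed simplex $\tau(x)$ of $K$. Let $O$ be the $\Delta$-complex with one simplex for each linear ordering of each simplex of $K$, and let $\pi:O\to K$ forget the ordering. Every total order $\prec$ on $\Gamma$ defines a continuous section $e_\prec:K\to O$.

The group $\Gamma$ acts freely on $O$, even if it has torsion, and $O/\Gamma$ is a finite complex. So $O/\Gamma$ is a retract of an open set $C$ in some $\R^c$. Pulling back the covering gives a principal $\Gamma$-covering $\hat C\supset O$ with an equivariant retraction onto $O$.

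For $o\in\hat C$, let $t_1\geq t_2\geq\cdots$ be the barycentric coordinates of its image in $O$, in decreasing order and completed by zeros. The invariant open sets $U_i=\{t_i>t_{i+1}\}$, $1\leq i\leq N$, cover $\hat C$. On $U_i$ the $i$ vertices of largest weight span an ordered face. Its first vertex $\ell_i(o)\in\Gamma$ is a locally constant equivariant function of $o$. Choose invariant smooth functions $\phi_i:\hat C\to[0,1]$, supported in $U_i$, with $\max_i\phi_i=1$. On $X=(\hat M\times\hat C)/\Gamma$ define $F:X\to\R^q$ by
$$
F_{i,\gamma}(x,o)=\phi_i(o)\,\rho\big((\ell_i(o)\gamma)^{-1}x\big),\qquad1\leq i\leq N,\quad\gamma\in\Gamma_D.
$$
The support of $F$ is proper over $C$. We claim that
\begin{equation}\label{Eq: four}
|F(x,o)|=4\quad\text{if }o\in O\text{ and }\pi(o)\in\tau(x).
\end{equation}
Indeed, choose $i$ with $\phi_i(o)=1$ and $\gamma'$ with $\rho(\gamma'^{-1}x)=4$. Both $\ell_i(o)$ and $\gamma'$ are vertices of $\tau(x)$. So $\gamma=\ell_i(o)^{-1}\gamma'$ lies in $\Gamma_D$, and $F_{i,\gamma}(x,o)=4$.

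The function $\delta(o,y)=\min_x|F(x,o)-y|$ descends to a continuous function on $C\times\R^q$. Put
$$
\mathcal W=\{(o,y):|y|>2,\ \delta(o,y)<2\},\qquad E=\mathcal W\cap\{\delta\leq1\}.
$$
On the covering $\hat{\mathcal W}\subset\hat C\times\R^q$ define the convex combination of vertices
$$
r(o,y)=\frac{\sum(y_{i,\gamma}-2)_+\,[\ell_i(o)\gamma]}{\sum(y_{i,\gamma}-2)_+}.
$$
If $|F(x,o)-y|<2$ and $y_{i,\gamma}\geq2$, then $F_{i,\gamma}(x,o)>0$. In that case $o\in U_i$ and $\ell_i(o)\gamma$ is a vertex of $\tau(x)$. Thus $r:\hat{\mathcal W}\to K$ is well defined, continuous and equivariant, and
\begin{equation}\label{Eq: carrier}
r(o,y)\in\tau(x)\quad\text{if }|F(x,o)-y|<2.
\end{equation}
Let $X_0=\{|F|>2\}\subset X$. The map $\Phi:X_0\to\mathcal W$ given by $\Phi(x,o)=(o,F(x,o))$ is smooth and proper, and its image lies in $E$.

{\it Step 2. A class that recovers $M$.} Let $\mathcal S\subset\mathcal W$ be the closed set defined in $\hat{\mathcal W}$ by the conditions $o\in O$ and $\pi(o)=r(o,y)$. By \eqref{Eq: four} and \eqref{Eq: carrier}, we have $3\leq|y|\leq5$ on $\mathcal S\cap E$. Since $O/\Gamma$ is compact, so is $\mathcal S\cap E$.

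Represent the Thom class of the diagonal in $\hat C\times\hat C$ by a singular $c$-cocycle which is invariant under the diagonal action and vanishes on simplices missing the diagonal. Such a cocycle can be lifted from the quotient. Pull it back to $\hat{\mathcal W}$ by
$$
(o,y)\mapsto\big(o,e_\prec r(o,y)\big).
$$
Its value on a given singular simplex depends only on the restriction of $\prec$ to a finite subset of $\Gamma$. Average this value over all orders of that subset. The average does not change when the subset is enlarged. We therefore obtain a $\Gamma$-invariant rational cocycle, which vanishes on simplices missing the preimage of $\mathcal S$. It defines a class
$$
\xi\in H^c(\mathcal W,\mathcal W\setminus\mathcal S;\Q).
$$

The class $\Phi^*\xi$ is supported in the compact set $\Phi^{-1}(\mathcal S\cap E)$. Let us evaluate it on a fiber of the submersion $X_0\to M$. This fiber is the open set $\{o\in\hat C:|F(x,o)|>2\}$, which contains the compact set $\pi^{-1}(\tau(x))$ by \eqref{Eq: four}. On the fiber, $r\Phi$ takes values in $\tau(x)$. Contracting $\tau(x)$ to a vertex deforms the map $o\mapsto(o,e_\prec r\Phi(x,o))$ to $o\mapsto(o,o_0)$. During this homotopy the preimage of the diagonal stays in $\pi^{-1}(\tau(x))$. So every order contributes the same value $\pm1$. It follows that $\Phi^*\xi\cap[X_0]$ projects to $\pm[M]$.

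The $\Gamma$-covering of $X$ is pulled back from $M$ and also from $C$. Hence the two resulting pull-backs of $A$, and of $\alpha$, agree on $X$. We conclude that
\begin{equation}\label{Eq: pairing}
\langle\Phi^*(\xi\cup\alpha)\cup\beta,[X_0]\rangle=\pm\langle\alpha\cup\beta,[M]\rangle\neq0.
\end{equation}

{\it Step 3. The parameter manifold.} Capping with the orientation class of $\mathcal W$ along the compact set $\mathcal S\cap E$ gives
$$
\zeta=(\xi\cup\alpha)\cap[\mathcal W]\in H_{q-n+2}(\mathcal W,\mathcal W\setminus E;A).
$$
Lemma \ref{Lem: untwisting} provides a compact oriented $(q+3-n)$-manifold $P$, a class $\eta$ and a map $j=(o,y):(P,\partial P)\to(\mathcal W,\mathcal W\setminus E)$, which we may take smooth. Let $\hat P$ be the pulled back covering, and set
$$
G(x,p)=F(x,o(p))-y(p).
$$
Property (i) is clear. Where $|G|\leq1$ we have $F\neq0$ and $j(p)\in E$. So $\{|G|\leq1\}$ is compact and lies over the interior of $P$.

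After a small translation of $y$, zero is a regular value of $G$. This means that $j$ is transverse to $\Phi$, with fiber product the closed $3$-manifold $Y_0=G^{-1}(0)$. Intersecting $\zeta$ with the proper map $\Phi$ gives a class in $H_2(X_0;A)$, which we compute in two ways. Under Poincar\'e duality, intersection corresponds to pull-back, so the class is $\pm\Phi^*(\xi\cup\alpha)\cap[X_0]$. On the other hand $\zeta=j_*(\eta\cap[P])$, so by transversality it is the image of $\pm\eta\cap[Y_0]$. Evaluating $\beta$ on this class and using \eqref{Eq: pairing} gives $\langle\eta\cup\beta,[Y_0]\rangle\neq0$. Replacing $P$ by its interior, we obtain (ii) and (iii).
\end{proof}

\subsection{Proof of Theorems \ref{Thm: weighted} and \ref{Thm: main}}
\begin{proof}[Proof of Theorem \ref{Thm: weighted}]
Choose $\epsilon>0$ with $R(g,f)>\sigma+3\epsilon$. In Proposition \ref{Prop: map} we have $\log(q+2)=O(D)$, so we can fix $D$ with
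$$
10^4(n+1)(5/D)^2\log(q+2)<\epsilon.
$$
This fixes $q,P,\eta$ and $G$. Next choose $\lambda>0$ with $9\pi^2\lambda^2(q+3)<\epsilon$. Proposition \ref{Prop: shortening} gives families $g'\geq\hat g$, $f'$ and $G'$ with $|G'-G|\leq1/2$, such that along each copy of $\hat M$
$$
R(g',f')>\sigma+2\epsilon,\qquad|\mathrm dG_i'|_{g'}\leq\lambda/2.
$$
Then $[G']=[G]$ and $\{|G'|\leq1/2\}\subset\{|G|\leq1\}$.

Let $U\Subset Z$ be an open neighborhood of $\{|G|\leq1\}$. Fix a metric $g_P$ on $P$. Using the local product structure, put $g_T=g'+T^2g_P$ on $Z$. In coordinates on $P$ dilated by $T$, all derivatives of $g_T$, $f'$ and $G'$ in the parameter directions tend to zero as $T\to\infty$, uniformly on $U$. So for large $T$ we have on $U$
$$
R(g_T,f')>\sigma+\epsilon,\qquad|\mathrm dG'_i|_{g_T}\leq\lambda.
$$
Put $h_i=3\pi\lambda\tan(\pi G_i')$ where $|G_i'|<1/2$, and $h_i=\pm\infty$ where $\pm G'_i\geq1/2$. Then $3|\mathrm dh_i|\leq h_i^2+9\pi^2\lambda^2$. Thus $h$ is $\sigma$-admissible with $B=9\pi^2\lambda^2g_T$, and its class in $Z$ is $[G]$.

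Proposition \ref{Prop: cutting} gives a closed oriented $3$-manifold $Y\subset Z$ in the class $[G]$ with $R(Y,f_Y)>\sigma>0$. Since $\langle\eta\cup\beta,[Y]\rangle\neq0$, the class $\beta$ is nonzero on $Y$. By Lemma \ref{Lem: three} there is an immersed sphere in $Y$ on which $\beta$ is nonzero and $\int\sigma\,\mathrm d\mu\leq8\pi$. The projection $(Z,g_T)\to(M,g)$ is $1$-Lipschitz because $g'\geq\hat g$. As $\sigma>0$, the projected sphere has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: main}]
By transfer, pull-back to a finite covering is injective on $H^*(M;A)$. So the hypothesis passes to the oriented double covering, and we may assume that $M$ is oriented. Choose $\alpha\in H^{n-2}(\Gamma;A)$ which is nonzero on $M$. Then $\alpha\cap[M]\neq0$ in $H_2(M;A)$, whose dual space is $H^2(M;A^*)$. Hence there is $\beta$ with $\langle\alpha\cup\beta,[M]\rangle\neq0$. Following \cite{Zhu}, we distinguish two cases.

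{\it Case 1. $\Ric(g)$ has a negative eigenvalue somewhere.} Choose a symmetric $2$-tensor $k\geq0$ with $\int_M\langle\Ric,k\rangle<0$, and put $g_t=g+tk$. Let $\lambda_t$ be the first eigenvalue of $-4\Delta_{g_t}+R(g_t)-R(g)$. It is simple, hence smooth in $t$, and $\lambda_0=0$ with constant eigenfunction. The variation formula for scalar curvature gives
$$
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\lambda_t=-\frac1{\vol(M,g)}\int_M\langle\Ric,k\rangle>0.
$$
Fix a small $t>0$ with $\lambda_t>0$, and let $v>0$ be a first eigenfunction. By \eqref{Eq: weight} we have $R(g_t,-2\log v)=R(g)+\lambda_t$. Apply Theorem \ref{Thm: weighted} to $g_t$ with $\sigma=R(g)+\lambda_t/2$. The resulting sphere $\iota$ has infinite order in $\pi_2(M)$, since $\beta$ defines a homomorphism from $\pi_2(M)$ to a $\Q$-vector space which is nonzero on it. As $g_t\geq g$,
$$
\int_{\mathbf S^2}R(g)\circ\iota\,\mathrm d\mu_{\iota^*g}\leq\frac{\max R(g)}{\max R(g)+\lambda_t/2}\int_{\mathbf S^2}\sigma\circ\iota\,\mathrm d\mu_{\iota^*g_t}<8\pi.
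$$

{\it Case 2. $\Ric(g)\geq0$.} By Cheeger and Gromoll \cite[Theorem 3]{CG}, the universal covering is a product $N\times\R^j$ with $N$ closed and simply connected, and $\Gamma$ modulo a finite normal subgroup is crystallographic of rank $j$. So $H^i(\Gamma;A)=0$ for $i>j$, which forces $j\geq n-2$. Either $N$ is a point and $g$ is flat, or $N$ is a $2$-sphere with nonnegative curvature. In the latter case a lift of any non-trivial sphere projects to $N$ with nonzero degree. The integral of $R(g)$ over it is therefore at least $\int_NR=8\pi$, and $N\times\{0\}$ attains this value. Hence $Q_{GB}(M,g)=8\pi$.

Flat manifolds have $\pi_2=0$, so the three alternatives exclude one another.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: dominated} and Corollary \ref{Cor: systole}}
\begin{proof}[Proof of Theorem \ref{Thm: dominated}]
Every $M$ is rationally essential in degree $0$, so let $p=n-2\geq1$. Suppose that $M$ is not rationally essential in degree $p$. Let $C_*$ be the rational singular chain complex of $\hat M$, let $F_*$ be a free resolution of $\Q$ over $\Q\Gamma$, and let $u:C_*\to F_*$ be an equivariant chain map preserving the augmentations.

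The quotient map $a:F_p\to A=F_p/\partial F_{p+1}$ is a cocycle, so $au_p$ is a coboundary. Since $C_{p-1}$ is free, we can write $au_p=as\partial$ for an equivariant map $s:C_{p-1}\to F_p$. The boundary map on $F_p$ factors through $a$, and so $(u_{p-1}-\partial s)\partial=0$. Replace $u_{p-1}$ by $u_{p-1}-\partial s$, and replace $u_i$ by zero for $i\geq p$. This gives an equivariant, augmentation preserving chain map $u'$ from $C_*$ to the truncated complex $F'=F_{\leq n-3}$.

Let $\Gamma$ act on $D_*=C_*(\hat X;\Q)$ through $\varphi$. The chain map induced by $\varphi$ factors as
$$
C_*(M;\Q)\longrightarrow(C_*\otimes C_*)_\Gamma\xrightarrow{\ \hat\varphi\otimes u'\ }(D_*\otimes F')_\Gamma\longrightarrow C_*(X;\Q).
$$
The first arrow is the Alexander--Whitney diagonal, and the last is given by the augmentation of $F'$ and the covering projection. Each $(D_*\otimes F_i)_\Gamma$ is a direct sum of copies of $D_*$, so its homology lies in degrees at most $2$. Hence $(D_*\otimes F')_\Gamma$ has no homology above degree $n-1$. This gives $\varphi_*[M]=0$, a contradiction.
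\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: systole}]
The metric is not flat, so Theorem \ref{Thm: main} gives $\pi_2(M)\neq0$ and
$$
\min_MR(g)\cdot\sys_2(M,g)\leq Q_{GB}(M,g)\leq8\pi.
$$
If equality holds throughout, the universal covering is $(\mathbf S^2,g_1)\times\R^{n-2}$, and $\sys_2$ is the area of $g_1$. The Gauss-Bonnet formula then shows that $R(g_1)$ is constant. The converse is clear.

Finally, suppose that $\hat M$ is homotopy equivalent to $\mathbf S^2$. Passing to the oriented double covering does not change $\sys_2$, so we may assume that $M$ is oriented. Theorem \ref{Thm: dominated} applies to the identity map of $M$. Thus $R(g)\geq2$ implies $\sys_2(M,g)\leq4\pi$.
\end{proof}

\end{document}
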